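\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{AlphTheorem}{Theorem}
\renewcommand{\theAlphTheorem}{\Alph{AlphTheorem}}
\newtheorem{AlphCorollary}[AlphTheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\title{On the size of multicoloured progression-free sets in $\F_p^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $k$-coloured progression-free set is a family of $k$-term arithmetic progressions with the following property: the only way to assemble a progression by taking each term from the corresponding position of some member of the family is to take all terms from the same member. For $k=3$, the slice rank method shows that such a family in $\F_p^n$ has size at most $\gamma^n$ for some $\gamma<p$. This coloured form of the cap set theorem underlies many of its applications.

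We prove that it has no analogue for long progressions. For every prime $p\geq 37$ and all $8\leq k\leq p$, we construct $k$-coloured progression-free sets in $\F_p^n$ of size $p^{n-O(n^{5/6})}$. Thus Behrend-type constructions exist in vector spaces over a fixed finite field. It follows that the removal lemma for $k$-term progressions in $\F_p^n$ does not have polynomial bounds, and that the $k$-term progression tensor has full asymptotic subrank over every field. The uncoloured problem remains open, but for these $k$ and $p$ no argument that also applies in the coloured setting can give an exponential bound for it.
\end{abstract}

\section{Introduction}

\subsection{Background and prior results}

Fix a prime $p$ and an integer $k$ with $3\leq k\leq p$. Must a subset of $\F_p^n$ without non-trivial $k$-term arithmetic progressions have exponentially small density? For $k=3$ the answer is yes, by the theorem of Ellenberg and Gijswijt \cite{EG}, which builds on work of Croot, Lev and Pach \cite{CLP}. This separates $\F_p^n$ sharply from the integers, where Salem and Spencer \cite{SS} and Behrend \cite{Behrend} found progression-free subsets of $\{1,\ldots,N\}$ of size $N^{1-o(1)}$. For $k\geq 4$ the question is open.

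The proof for $k=3$, especially in Tao's slice rank formulation, gives a stronger statement in which the three terms range over different sets. To state it, we write a \emph{progression} in $\F_p^n$ as a pair $e=(x,d)\in\F_p^n\times\F_p^n$, with \emph{difference} $d$ and \emph{terms}
\[ e_i=x+id \qquad (i=0,\ldots,k-1). \]
We allow $d=0$, and we identify $e$ with its tuple of terms.

\begin{definition}\label{def:coloured}
A set $Q$ of progressions in $\F_p^n$ is called:
\begin{enumerate}[label=(\alph*)]
\item a \emph{matching} if the map $e\mapsto e_i$ is injective on $Q$ for every $i$;
\item a \emph{$k$-coloured progression-free set} if, for all $e^{(0)},\ldots,e^{(k-1)}\in Q$, the tuple $(e^{(0)}_0,\ldots,e^{(k-1)}_{k-1})$ is a progression only when $e^{(0)}=\cdots=e^{(k-1)}$.
\end{enumerate}
We write $M_k(\F_p^n)$ for the largest size of a $k$-coloured progression-free set in $\F_p^n$.
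\end{definition}

Every $k$-coloured progression-free set is a matching, so $M_k(\F_p^n)\leq p^n$. A set $S\subseteq\F_p^n$ has no non-trivial $k$-term progression precisely when the constant progressions $(x,0)$, $x\in S$, form a $k$-coloured progression-free set. For $k=3$, multiplying the middle terms by $-2$ turns Definition~\ref{def:coloured}(b) into the definition of a tricoloured sum-free set.

\begin{theorem}[{\cite{BCCGNSU}}]\label{thm:three}
For every odd prime $p$ there is a constant $\Gamma_p<0.92\,p$ such that $M_3(\F_p^n)\leq(\Gamma_p)^n$ for all $n$.
\end{theorem}

The constant given by the proof is optimal, by work of Kleinberg, Sawin and Speyer \cite{KSS}, Norin \cite{Norin} and Pebody \cite{Pebody}. Lov\'asz and Sauermann \cite{LS} extended this to one equation in any number of variables.

Many applications of the cap set theorem need this coloured form. It was used to limit the group-theoretic approach to matrix multiplication \cite{BCCGNSU}. Fox and Lov\'asz \cite{FL} deduced from it a polynomial bound in the arithmetic triangle removal lemma, which was extended to longer single equations in \cite{FLS}. It is also the basis of the `replacement trick' of van Dobben de Bruyn and Gijswijt \cite{DG}, which finds non-degenerate solutions to linear systems with repeated columns.

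Exponential bounds for further classes of systems were proved by Sauermann \cite{Sauermann} and Gijswijt \cite{Gijswijt}. Outside the fields $\F_2$ and $\F_3$, these results concern systems with more than twice as many variables as equations. A $k$-term progression is described by $k-2$ equations, so it falls outside this range as soon as $k\geq4$.

It is known that the slice rank itself does not help for longer progressions. Sawin and Tao \cite{ST} showed this for $k\geq 8$. Karingula and Lovett \cite{KL} proved that, for all $k\geq4$, every tensor whose support is the set of $k$-term progressions has maximal slice rank. Results of this kind do not decide whether Theorem~\ref{thm:three} extends. For instance, the theorem of Karingula and Lovett applies equally to sunflowers with $k\geq4$ petals. Nevertheless, Buci\'c, He and Lee \cite{BHL} have since proved the Erd\H{o}s--Szemer\'edi sunflower conjecture, and their bound for vector sunflowers also holds in coloured form. To our knowledge, it was not known for any $4\leq k\leq p$ whether $M_k(\F_p^n)$ is exponentially smaller than $p^n$.

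\subsection{Main results of this paper}

Our main result is that Theorem~\ref{thm:three} fails for long progressions. Throughout the paper, implied constants may depend on $p$.

\begin{AlphTheorem}\label{thm:main}
Let $p\geq37$ be prime, and let $8\leq k\leq p$. Then
\[ M_k(\F_p^n)\geq p^{\,n-O(n^{5/6})}. \]
This bound is attained by a set of progressions whose differences lie in $\{0,1\}^n$.
\end{AlphTheorem}

The construction comes from a phenomenon which already occurs at positive density. We describe it using the following terminology.

\begin{definition}\label{def:rigid}
A \emph{weighting} is a function $\mu$ from the progressions in $\F_p^n$ to the non-negative reals. Its \emph{$i$-th marginal} is the function on $\F_p^n$ given by $\mu_i(z)=\sum_{e\,:\,e_i=z}\mu(e)$.

Let $T\subseteq\{0,\ldots,k-1\}$. A set $C$ of progressions is \emph{$T$-rigid} if the following holds: whenever $\mu$ is a weighting supported on $C$, and $\nu$ is any weighting with $\nu_i=\mu_i$ for all $i\in T$, we have $\nu=\mu$. If $T=\{0,\ldots,k-1\}$, we simply say that $C$ is \emph{rigid}.
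\end{definition}

Rigid matchings play the role of the border tricoloured sum-free sets of \cite{BCCGNSU}, a notion which goes back to Strassen's degenerations \cite{Strassen}. The standard example lives in a cyclic group, where the constant progressions in an interval of density $\frac12$ form a rigid matching. This is the fact behind the Salem--Spencer construction. For $k=3$, rigid matchings in $\F_p^n$ are exponentially small, by Theorem~\ref{thm:three} and Lemma~\ref{lem:types} below. For $k\geq8$, they can be as dense as the cyclic example.

\begin{AlphTheorem}\label{thm:rigid}
Let $p\geq37$ be prime, and let $8\leq k\leq p$. Then, for every $n\geq1$, there is a rigid matching of more than $\frac12p^n$ progressions in $\F_p^n$.
\end{AlphTheorem}

With six or seven terms, the method loses an additive constant in the base of the exponent. This should be compared with the constant factor in Theorem~\ref{thm:three}.

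\begin{AlphTheorem}\label{thm:six}
Let $p\geq11$ be prime, and let $6\leq k\leq p$. Then $M_k(\F_p^n)\geq(p-4)^{n-o(n)}$.
\end{AlphTheorem}

We give two applications. The first concerns the removal lemma of Kr\'al', Serra and Vena \cite{KSV} and Shapira \cite{Shapira}. It implies that for every $\varepsilon>0$ there is a $\delta>0$ with the following property: if $X_0,\ldots,X_{k-1}\subseteq\F_p^n$, and $X_0\times\cdots\times X_{k-1}$ contains a matching of $\varepsilon p^n$ progressions, then it contains at least $\delta p^{2n}$ progressions. For $k=3$ one can take $\delta=\varepsilon^{O(1)}$ \cite{FL}. For long progressions one cannot.

\begin{AlphCorollary}\label{cor:removal}
Let $p\geq37$ be prime, and let $8\leq k\leq p$. There is a constant $c>0$ such that, for every sufficiently small $\varepsilon>0$ and all sufficiently large $n$, there are sets $X_0,\ldots,X_{k-1}\subseteq\F_p^n$ whose product contains a matching of at least $\varepsilon p^n$ progressions, but at most
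\[ \exp\bigl(-c\,(\log(1/\varepsilon))^{6/5}\bigr)\cdot p^{2n} \]
progressions in total.
\end{AlphCorollary}

The second application concerns tensor methods.

\begin{AlphCorollary}\label{cor:tensor}
Let $p\geq37$ be prime, let $8\leq k\leq p$, and let $\mathbb K$ be any field. Suppose that $f:(\F_p^n)^k\to\mathbb K$ vanishes outside the progressions, and is non-zero on every progression with difference in $\{0,1\}^n$. Then $f$ has a diagonal subtensor with at least $p^{n-O(n^{5/6})}$ non-zero entries.
\end{AlphCorollary}

In particular, the indicator tensor of the $k$-term progressions in $\F_p$ has asymptotic subrank $p$ over every field. So it does not help to replace the slice rank by any other upper bound on the subrank. A barrier of this type was found for corners by Christandl, Fawzi, Ta and Zuiddam \cite{CFTZ}. Their proof uses that the corner tensor is tight, so that a theorem of Strassen applies. The progression tensor is not tight, because the terms of a random progression are pairwise independent.

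We do not settle the uncoloured problem for any $k\geq4$. See \S\ref{sec:limits} for a discussion of what remains open.

\subsection{Overview of the main ideas and organization of this paper}

\paragraph{Main ideas.}
The progressions with difference $0$ or $1$ in an arc of $\F_p$ of length about $p/2$ form a rigid set, essentially because they behave as they would in $\Z$. Restricting all $n$ coordinates to such an arc costs a factor $2^n$.

To avoid this loss, we cover $\F_p$ by two slightly overlapping arcs, and we let the \emph{difference} in each coordinate select the arc for the next coordinate. A single term of a progression does not reveal its difference. So each term still ranges over both arcs, although each progression is confined to one of them.

The resulting set is explicit. Given $x=(x(1),\ldots,x(n))\in\{0,\ldots,p-1\}^n$, put $d(n)=0$, and for $c=n,\ldots,1$ put
\[ d(c-1)=\begin{cases}0,&\text{if } x(c)+7d(c)\leq (p+11)/2;\\ 1,&\text{otherwise.}\end{cases} \]
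The matching of Theorem~\ref{thm:rigid} consists of the progressions $(x,(d(1),\ldots,d(n)))$ for which $d(0)=0$.

Rigidity is proved one coordinate at a time, by what we call the `relay trick'. We order the progressions constructed so far in such a way that, in several of its positions, each progression shares its term only with earlier ones. Once the extensions of the earlier progressions are known, they can be subtracted from the marginals in those positions. What is left is confined to one arc, and this determines the extensions of the current progression. Because the arcs overlap, the extended progressions can be ordered in the same way, so the process never needs to be restarted.

\paragraph{The constants.}
One of the two arcs must be slightly longer than $p/2$. We use three positions to control the short arc and five to control the long one, which explains the condition $k\geq8$. The exponent $5/6$ can be replaced by a number which tends to $2/3$ as $p\to\infty$; see Remark~\ref{rem:exponent}.

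\paragraph{Organization of the paper.}
In \S\ref{sec:prelim} we collect some elementary facts about rigid sets. In \S\ref{sec:relay} we prove the relay trick. In \S\ref{sec:construction} we construct the two arcs and prove Theorems~\ref{thm:rigid} and~\ref{thm:six}. Theorem~\ref{thm:main} is proved in \S\ref{sec:main}, and the corollaries in \S\ref{sec:applications}. The proofs do not depend on any external results.

\section{Preliminaries on rigid sets}\label{sec:prelim}

From now on, $p$ is an odd prime. We write $[a,b]$ for the set of integers $z$ with $a\leq z\leq b$, and $\one_C$ for the indicator function of $C$. Note that a subset of a $T$-rigid set is $T$-rigid. Note also that $M_k(\F_p^n)$ is non-decreasing in $n$, since we may append zero coordinates.

Rigidity only has to be tested on one weighting.

\begin{lemma}\label{lem:indicator}
Suppose that $\one_C$ is the only weighting whose $i$-th marginal is $(\one_C)_i$ for all $i\in T$. Then $C$ is $T$-rigid.
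\end{lemma}
\begin{proof}
Let $\mu$ and $\nu$ be as in Definition~\ref{def:rigid}. For small $\varepsilon>0$, the function $\one_C+\varepsilon(\nu-\mu)$ is non-negative, because $\mu$ is supported on $C$. It has the same $i$-th marginal as $\one_C$ for all $i\in T$, so it equals $\one_C$. Hence $\nu=\mu$.
\end{proof}

The next lemma is a variant of the convexity argument of Salem--Spencer and Behrend.

\begin{lemma}\label{lem:integers}
Let $\mu$ and $\nu$ be finitely supported non-negative functions on the integer progressions $(y_0,y_1,y_2)=(y,y+d,y+2d)$, with the same three marginals. If $\mu$ is supported on progressions with $d\in\{0,1\}$, then $\nu=\mu$.
\end{lemma}
\begin{proof}
We have
\[ 2d(d-1)=(y_0^2+y_0)-2y_1^2+(y_2^2-y_2). \]
So the weighted sum of $d(d-1)$ depends only on the marginals. It vanishes for $\mu$, and therefore for $\nu$. Since $d(d-1)>0$ for all integers $d\notin\{0,1\}$, it follows that $\nu$ is also supported on progressions with $d\in\{0,1\}$. Consequently
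\[ \nu(y,1)=\sum_{z\leq y}\bigl(\nu_0(z)-\nu_1(z)\bigr)\qquad\text{and}\qquad \nu(y,0)=\nu_0(y)-\nu(y,1). \]
The same formulas hold for $\mu$, so $\nu=\mu$.
\end{proof}

\begin{corollary}\label{cor:short}
Let $a,b\in\Z$ and $0\leq i\leq k-3$, and put $I_j=[a+jb,\ a+jb+\frac{p-1}{2}]$ for $j=0,1,2$. Let $C$ be a set of progressions in $\F_p$. Suppose that every member of $C$ is the reduction modulo $p$ of an integer progression $e$ with difference $0$ or $1$ and with $e_{i+j}\in I_j$ for $j=0,1,2$. Then $C$ is $\{i,i+1,i+2\}$-rigid.
\end{corollary}
\begin{proof}
Let $\mu$ and $\nu$ be as in Definition~\ref{def:rigid}. If $e$ lies in the support of $\mu$ or $\nu$, then $e_{i+j}$ has a unique representative $y_j\in I_j$. The integer $y_0-2y_1+y_2$ is divisible by $p$ and has absolute value at most $p-1$, so it is zero. Thus $\mu$ and $\nu$ lift to functions on the three-term integer progressions, and Lemma~\ref{lem:integers} applies.
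\end{proof}

Finally, we record the standard way to turn a rigid matching into a coloured progression-free set (compare \cite{SS,BCCGNSU,CFTZ}).

\begin{lemma}\label{lem:types}
If $\F_p^m$ contains a rigid matching $P$ of size $L$, then $M_k(\F_p^{mt})\geq L^t/(t+1)^L$ for all $t\geq1$.
\end{lemma}
\begin{proof}
A progression in $\F_p^{mt}$ is a sequence of $t$ progressions in $\F_p^m$. Associate to it the weighting which counts how often each progression occurs in the sequence. The elements of $P^t$ give at most $(t+1)^L$ different weightings. So there is a set $Q\subseteq P^t$ of size at least $L^t/(t+1)^L$ whose elements all give the same weighting $\mu$.

Let $w^{(0)},\ldots,w^{(k-1)}\in Q$, and suppose that $y=(w^{(0)}_0,\ldots,w^{(k-1)}_{k-1})$ is a progression. Its weighting $\nu$ satisfies $\nu_i=\mu_i$ for every $i$, because $y_i=w^{(i)}_i$. By rigidity $\nu=\mu$, so $y\in P^t$. Since $P^t$ is a matching, it follows that $w^{(i)}=y$ for all $i$.
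\end{proof}

\section{The relay trick}\label{sec:relay}

In this section we show how a suitable configuration in $\F_p$ produces rigid sets in every dimension.

\begin{definition}\label{def:relay}
A \emph{relay} consists of two disjoint sets $C_0,C_1\subseteq\F_p\times\{0,1\}$ of progressions (the \emph{cells}), two disjoint sets $T_0,T_1\subseteq\{0,\ldots,k-1\}$, and a total order on $C_0\cup C_1$, subject to the following conditions.
\begin{enumerate}[label=(\alph*)]
\item The cell $C_0$ is $T_0$-rigid, and the cell $C_1$ is $T_1$-rigid.
\item Suppose that $u,v\in C_0\cup C_1$ have differences $0$ and $1$ respectively, and that $u_i=v_i$ for some $i\in T_0\cup T_1$. Then one of the following holds:
\begin{itemize}
\item $u\in C_0$ and $v\in C_1$;
\item $u$ and $v$ lie in the same cell, with $v<u$ if $i\in T_0$, and $u<v$ if $i\in T_1$.
\end{itemize}
\end{enumerate}
We say that $v$ is \emph{crossing} if the first alternative in (b) occurs for some $u$ and $i$. In particular, no element of $C_0$ is crossing.
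\end{definition}

Fix a relay for the rest of this section. We view a progression $r$ in $\F_p^m$ as a \emph{word} $r(1)\cdots r(m)$, whose \emph{letters} $r(c)$ are the progressions in $\F_p$ formed by its coordinates. As before, $r_i\in\F_p^m$ denotes its $i$-th term.

\begin{definition}
A non-empty word with letters in $C_0\cup C_1$ is \emph{admissible} if, for $\sigma=0,1$, every letter which directly follows a letter of difference $\sigma$ belongs to $C_\sigma$. The \emph{type} of an admissible word is the difference of its last letter. An admissible word is \emph{grounded} if at least one of its letters is not crossing.
\end{definition}

We order the admissible words of a given length lexicographically, with the first letter the most significant.

\begin{lemma}\label{lem:order}
Let $r$ and $s$ be admissible words of the same length, and suppose that $r_i=s_i$ for some $i\in\{0,\ldots,k-1\}$.
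\begin{enumerate}[label=\textup{(\roman*)}]
\item If $r$ and $s$ have the same type, then $r=s$.
\item Suppose that $r$ has type $0$, and that $s$ has type $1$ and is grounded. Then $s<r$ if $i\in T_0$, and $r<s$ if $i\in T_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both parts are proved by induction on the length. Write $r=r'u$ and $s=s'v$, where $u$ and $v$ are the last letters. Then $u_i=v_i$ and $r'_i=s'_i$.

(i) The letters $u$ and $v$ have the same difference and the same $i$-th term, so $u=v$. If $r'$ and $s'$ are non-empty, then their types are determined by the cell containing this letter. So they have the same type, and $r'=s'$ by induction.

(ii) Let $i\in T_0\cup T_1$. The letters $u$ and $v$ have differences $0$ and $1$, so Definition~\ref{def:relay}(b) leaves two cases.

If $u$ and $v$ lie in the same cell, then $r'$ and $s'$ are empty or have the same type. Hence $r'=s'$ by (i), and the order of $r$ and $s$ is that of $u$ and $v$. This is the required order.

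Otherwise $u\in C_0$ and $v\in C_1$, so $v$ is crossing. Since $s$ is grounded, $s'$ is non-empty and grounded. By admissibility, $r'$ has type $0$ and $s'$ has type $1$. By induction, $r'$ and $s'$ are in the required order, and hence so are $r$ and $s$.
\end{proof}

\begin{lemma}[`Relay trick']\label{lem:relay}
Let $m\geq1$, and let $R$ be the set of grounded admissible words of length $m$. Let $\mu$ and $\nu$ be weightings on the progressions in $\F_p^{m+1}$ such that:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\mu_i=\nu_i$ for all $i\in T_0\cup T_1$;
\item every word in the support of $\mu$ or $\nu$ begins with an element of $R$;
\item every word in the support of $\mu$ is admissible.
\end{enumerate}
Then $\mu=\nu$.
\end{lemma}
\begin{proof}
For $r\in R$, define weightings $\mu^r$ and $\nu^r$ on the progressions in $\F_p$ by $\mu^r(e)=\mu(re)$ and $\nu^r(e)=\nu(re)$. By (ii), it is enough to show that $\mu^r=\nu^r$ for all $r\in R$. Suppose that this fails. Let $r$ be the smallest counterexample, and let $\sigma$ be its type.

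Let $i\in T_\sigma$. Restrict the identity $\mu_i=\nu_i$ to the vectors whose first $m$ coordinates are given by $r_i$. By (ii), this yields the following identity of functions on $\F_p$:
\[ \sum_{s\in R\,:\,s_i=r_i}(\mu^s)_i=\sum_{s\in R\,:\,s_i=r_i}(\nu^s)_i. \]
Any $s\neq r$ in these sums has type $1-\sigma$, by Lemma~\ref{lem:order}(i). Since $i\in T_\sigma$, Lemma~\ref{lem:order}(ii) gives $s<r$, and so $\mu^s=\nu^s$. Cancelling these terms leaves $(\mu^r)_i=(\nu^r)_i$.

This holds for every $i\in T_\sigma$. By (iii), $\mu^r$ is supported on $C_\sigma$, which is $T_\sigma$-rigid. Therefore $\mu^r=\nu^r$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:words}
Let $P_n$ be the set of admissible words of length $n$ whose first letter lies in $C_0$. Then $P_n$ is rigid. For $\sigma=0,1$, the words of type $\sigma$ in $P_n$ form a rigid matching.
\end{corollary}
\begin{proof}
The set $P_1=C_0$ is rigid. Suppose that $P_n$ is rigid. Let $\mu$ be supported on $P_{n+1}$, and let $\nu$ have the same marginals. Summing over the last letter gives two weightings in dimension $n$ with the same marginals, the first of which is supported on $P_n$. These weightings are therefore equal, so every word in the support of $\nu$ begins with an element of $P_n$. All elements of $P_n$ are grounded, so Lemma~\ref{lem:relay} gives $\mu=\nu$. This proves the first statement by induction. The second follows from Lemma~\ref{lem:order}(i).
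\end{proof}

\section{Proof of Theorem~\ref{thm:rigid} and Theorem~\ref{thm:six}}\label{sec:construction}

In this section we construct two relays. Unless stated otherwise, elements of $\F_p$ are represented by integers in $[0,p-1]$. We first deal with the ordering condition.

\begin{lemma}\label{lem:arcs}
Let $k_0$ and $h$ be integers with $4\leq k_0\leq k$ and $k_0\leq h\leq p$. Put
\[ T_1=\{0,1,2\},\qquad T_0=\{3,\ldots,k_0-1\}, \]
\[ C_0=\bigl\{(x,d)\in[0,p-1]\times\{0,1\} \mid x+(k_0-1)d\leq h-1\bigr\}, \]
and let $C_1$ be any subset of $(\F_p\times\{0,1\})\setminus C_0$. Order the progressions $(x,d)$ by the real number $x+\frac52d$. Then condition \textup{(b)} of Definition~\ref{def:relay} holds.
\end{lemma}
\begin{proof}
Let $u=(y,0)$ and $v=(x,1)$ belong to $C_0\cup C_1$, with $y\equiv x+i\pmod p$ and $0\leq i\leq k_0-1$. If $v\in C_0$, then $x+i\leq h-1$, so $y=x+i$ and $u\in C_0$. If $u,v\in C_1$, then $y\geq h>i$, so again $y=x+i$. Hence, unless $u\in C_0$ and $v\in C_1$, the two progressions lie in the same cell and $y=x+i$ as integers. In that case $v<u$ if $i\geq3$, and $u<v$ if $i\leq2$.
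\end{proof}

For Theorem~\ref{thm:rigid} the two cells have to cover $\F_p\times\{0,1\}$. Then one of them is too long for Corollary~\ref{cor:short}, and we must rule out progressions with difference close to $p/2$, which jump back and forth between the two ends of the arc.

\begin{lemma}\label{lem:long}
Let $p\geq37$, $k_0=8$ and $h=(p+13)/2$. Then the set $C_0$ from Lemma~\ref{lem:arcs} is $\{3,4,5,6,7\}$-rigid.
\end{lemma}
\begin{proof}
We describe a progression $e$ by the integers $(z_1,\ldots,z_5)\in[0,p-1]^5$ representing $(e_3,\ldots,e_7)$. In this proof, `marginals' refers to these five terms. The set $C_0$ consists of
\[ u_a=(a,a,a,a,a)\quad(0\leq a\leq h-1),\qquad v_a=(a,a+1,\ldots,a+4)\quad(3\leq a\leq h-5). \]
Let $\nu$ be a weighting with the same marginals as $\one_{C_0}$. By Lemma~\ref{lem:indicator}, it suffices to show that $\nu=\one_{C_0}$.

\medskip\noindent\textbf{Step 1: trimming the ends.}
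We claim that a progression is constant if $z_1,\ldots,z_5$ lie in a subinterval of $[0,h-1]$ which has $z_3$ as an endpoint. Indeed, if $d$ is its difference, then each of $\pm d$ and $\pm2d$ is congruent to an element of $[0,h-1]$. If $d\neq0$, it follows that the representatives of $d$ and $2d$ both lie in
\[ [p-h+1,\ h-1]=\bigl[\tfrac{p-11}{2},\ \tfrac{p+11}{2}\bigr]. \]
But if $d$ lies in this interval, then $2d$ is congruent to an element of $[-11,11]$. This is a contradiction, since $11<\frac{p-11}{2}$. The claim follows.

Every progression in the support of $\nu$ has $z_1,\ldots,z_5\in[0,h-1]$, and those with $z_3=0$ have total weight $1$. By the claim, $\nu(u_0)=1$. In the same way, $\nu(u_{h-1})=1$. Subtract these two progressions from both $\nu$ and $\one_{C_0}$. The remaining marginals are supported on $[1,h-1]$, and $z_3=1$ has total weight $1$, so $\nu(u_1)=1$. All $v_a$ have their terms in $[3,h-1]$ and have $z_3\geq5$, so we can repeat this argument twice more to find $\nu(u_2)=\nu(u_3)=1$.

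Let $\nu'$ and $\mu'$ be obtained from $\nu$ and $\one_{C_0}$ by subtracting $u_0,u_1,u_2,u_3$ and $u_{h-1}$. These are weightings with the same marginals. Put $g=h-2=(p+9)/2$. From the marginals of $\mu'$ we see that every progression in the support of $\nu'$ satisfies
\begin{equation}\label{eq:ranges}
z_1\in[3,g],\qquad z_2,z_3,z_4\in[4,g],\qquad z_5\in[4,g+1].
\end{equation}

\medskip\noindent\textbf{Step 2: at most two progressions wrap around.}
Consider a progression satisfying \eqref{eq:ranges}. The integer $D=z_2-2z_3+z_4$ is divisible by $p$, and $|D|\leq2(g-4)=p+1$. We distinguish three cases, using that $z_3-z_1\equiv z_4-z_2\equiv z_5-z_3\pmod p$.
\begin{itemize}
\item Suppose that $D=0$. Then $|z_3-z_2|=|z_4-z_3|\leq\frac{p+1}{4}$, whereas $|z_2-z_1|$ and $|z_5-z_4|$ are at most $g-3=\frac{p+3}{2}$. The four consecutive differences are congruent modulo $p$, and $\frac{p+1}{4}+\frac{p+3}{2}<p$, so they are equal. Thus $(z_1,\ldots,z_5)$ is an integer progression.
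\item Suppose that $D=p$. Then $2z_3=z_2+z_4-p\leq9$, so $z_3=4$ and $\{z_2,z_4\}=\{g-1,g\}$. Since $z_5\neq3$, we must have $z_4-z_2=1$. So the progression is
\[ A=(3,\ g-1,\ 4,\ g,\ 5). \]
\item Suppose that $D=-p$. Then $2z_3=z_2+z_4+p\geq2g-1$, so $z_3=g$ and $\{z_2,z_4\}=\{4,5\}$. Since $z_1\neq g+1$, we must have $z_4-z_2=1$. So the progression is
\[ B=(g-1,\ 4,\ g,\ 5,\ g+1). \]
\end{itemize}

\medskip\noindent\textbf{Step 3: a parity argument.}
Consider the functions
\[ f_1=(-1)^{z_1}-(-1)^{z_3}\qquad\text{and}\qquad f_2=(-1)^{z_2}-(-1)^{z_4}. \]
They vanish on integer progressions, and their weighted sums depend only on the marginals. So their weighted sums are zero for $\mu'$, and hence for $\nu'$. Writing $\eta=(-1)^g$, we obtain
\[ -2\,\nu'(A)-2\eta\,\nu'(B)=0\qquad\text{and}\qquad-2\eta\,\nu'(A)+2\,\nu'(B)=0. \]
These equations force $\nu'(A)=\nu'(B)=0$. Therefore $\nu'$ is supported on integer progressions. Lemma~\ref{lem:integers}, applied to $(z_2,z_3,z_4)$, gives $\nu'=\mu'$.
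\end{proof}

\begin{proposition}\label{prop:eight}
Let $p\geq37$ and $8\leq k\leq p$. In Lemma~\ref{lem:arcs}, take $k_0=8$, $h=(p+13)/2$ and $C_1=(\F_p\times\{0,1\})\setminus C_0$. This defines a relay with at most $14$ crossing progressions.
\end{proposition}
\begin{proof}
Condition (b) is Lemma~\ref{lem:arcs}, and $C_0$ is $T_0$-rigid by Lemma~\ref{lem:long}. The cell $C_1$ consists of the $(x,0)$ with $x\in[h,p-1]$ and the $(x,1)$ with $x\in[h-7,p-1]$. Regard these as integer progressions. Since $h-7=\frac{p-1}{2}$, their $j$-th terms lie in $[\frac{p-1}{2}+j,\ p-1+j]$ for $j=0,1,2$. So $C_1$ is $T_1$-rigid by Corollary~\ref{cor:short}.

If $(x,1)\in C_1$ is crossing, then one of $x,\ldots,x+7$ is congruent to an element of $[0,h-1]$. This requires $x\in[h-7,h-1]\cup[p-7,p-1]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Apply Corollary~\ref{cor:words} to the relay of Proposition~\ref{prop:eight}. Let $a_n$ and $b_n$ be the numbers of words of type $0$ and type $1$ in $P_n$, and put $(a_0,b_0)=(1,0)$. Counting the letters of each difference in each cell, we find
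\[ a_{n+1}=h\,a_n+(p-h)\,b_n,\qquad b_{n+1}=(h-7)\,a_n+(p-h+7)\,b_n. \]
Hence $a_n-b_n=7^n$, and $a_{n+1}=p\,a_n-(p-h)7^n$. Since $p-h=\frac{p-13}{2}$, it follows that
\[ a_n=p^n-\frac{p-13}{2}\cdot\frac{p^n-7^n}{p-7}>\frac12p^n. \]
So the words of type $0$ in $P_n$ form a rigid matching of the required size.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:six}]
In Lemma~\ref{lem:arcs}, take $k_0=6$, $h=(p+1)/2$ and
\[ C_1=\{(x,0)\mid x\in[h,p-1]\}\cup\{(x,1)\mid x\in[h,p-2]\}. \]
Regard the members of both cells as integer progressions. The terms with index $3,4,5$ of a member of $C_0$ lie in $[0,\frac{p-1}{2}]$, and the terms with index $0,1,2$ of a member of $C_1$ lie in $[\frac{p+1}{2},p]$. By Corollary~\ref{cor:short} and Lemma~\ref{lem:arcs}, we have a relay.

Its cells have sizes $p-4$ and $p-2$, so $|P_m|\geq(p-4)^m$ for all $m$. By Corollary~\ref{cor:words}, there is a rigid matching in $\F_p^m$ of size at least $\frac12(p-4)^m$. Letting $t\to\infty$ in Lemma~\ref{lem:types}, we get
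\[ \liminf_{n\to\infty}M_k(\F_p^n)^{1/n}\geq2^{-1/m}(p-4). \]
The theorem follows by letting $m\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Theorem~\ref{thm:rigid} and Lemma~\ref{lem:types} already show that $M_k(\F_p^n)=p^{n-o(n)}$. To get a power saving in the error term, we discard the words which contain a long run of crossing letters. The relay trick can then be applied to short subwords, so far fewer frequencies have to be fixed.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We use the relay of Proposition~\ref{prop:eight}. Define $\theta$ by $p^{-\theta}=14/p$. Then $\theta>\frac14$, because $14^4<37^3$. Put
\[ m=\lfloor n^{1/6}\rfloor\qquad\text{and}\qquad t=\lfloor n/m\rfloor, \]
and let $\ell$ be the least positive integer with $(14/p)^\ell\leq\frac{1}{7m}$. Then $p^\ell=O(m^{1/\theta})$.

\medskip\noindent\textbf{Step 1: the rows.}
Let $W$ be the set of admissible words of length $m$ and type $0$ which begin with a letter from $C_0$ and do not contain $\ell$ consecutive crossing letters.

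The cells partition $\F_p\times\{0,1\}$. Hence every $x\in\F_p^m$ is the initial term of exactly one admissible word of each type: the differences of its letters are determined from right to left. Choose $x$ uniformly at random, and consider the corresponding word of type $0$. Its first letter belongs to $C_0$ whenever the first coordinate of $x$ lies in $[0,h-8]$, which happens with probability $\frac{p-1}{2p}$. A letter can only be crossing if the corresponding coordinate of $x$ lies in a fixed set of size $14$. Therefore
\[ \frac{|W|}{p^m}\geq\frac{p-1}{2p}-m\Bigl(\frac{14}{p}\Bigr)^{\ell}\geq\frac{18}{37}-\frac17>\frac13. \]

\medskip\noindent\textbf{Step 2: fixing the frequencies.}
View a progression in $\F_p^{mt}$ as an array of letters with $t$ rows and $m$ columns. For $c\in[1,m]$, let $J_c=[\max(1,c-\ell),\,c]$. The \emph{profile} of an array is the sequence of weightings $(\mu^{[1]},\ldots,\mu^{[m]})$, where $\mu^{[c]}(r)$ is the number of rows whose restriction to the columns in $J_c$ is the word $r$.

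There are at most $2p^{\ell+1}$ admissible words of length $|J_c|$. So the number of profiles of arrays in $W^t$ is at most
\[ (t+1)^{2mp^{\ell+1}}=\exp\bigl(O(m^{1+1/\theta}\log(n+1))\bigr)=\exp\bigl(O(n^{5/6})\bigr), \]
where we used that $1+1/\theta<5$. Let $Q\subseteq W^t$ be a largest set of arrays with a common profile, and denote this profile by $(\mu^{[1]},\ldots,\mu^{[m]})$. Since $mt\geq n-m$ and $t=O(n^{5/6})$, we have
\[ |Q|\geq p^{mt}\,3^{-t}\exp\bigl(-O(n^{5/6})\bigr)\geq p^{n-O(n^{5/6})}. \]

\medskip\noindent\textbf{Step 3: $Q$ is a $k$-coloured progression-free set.}
Let $w^{(0)},\ldots,w^{(k-1)}\in Q$, and suppose that $y=(w^{(0)}_0,\ldots,w^{(k-1)}_{k-1})$ is a progression. Let $(\nu^{[1]},\ldots,\nu^{[m]})$ be its profile. The $i$-th marginal of $\nu^{[c]}$ depends only on the term $y_i=w^{(i)}_i$. So $\nu^{[c]}$ and $\mu^{[c]}$ have the same marginals, for every $c$.

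We prove by induction on $c$ that $\nu^{[c]}=\mu^{[c]}$. For $c=1$, this holds because $\mu^{[1]}$ is supported on the rigid set $C_0$.

Let $c\geq2$, and put $J=J_c\setminus\{c\}$. The restriction to $J$ of any word in $W$ is admissible. It is also grounded, because $J$ either contains the first column or consists of $\ell$ consecutive columns. Since $J\subseteq J_{c-1}$ and $\nu^{[c-1]}=\mu^{[c-1]}$, every row of $y$ agrees on $J$ with some word in $W$. Thus every word in the support of $\mu^{[c]}$ or $\nu^{[c]}$ begins with a grounded admissible word of length $|J|$. Moreover, the support of $\mu^{[c]}$ consists of admissible words. Lemma~\ref{lem:relay} now gives $\nu^{[c]}=\mu^{[c]}$, which completes the induction.

Any two consecutive columns lie in a common $J_c$, so every row of $y$ is admissible. Taking $c=m$ shows that every row of $y$ has type $0$. For each $i$, the same is true of the rows of $w^{(i)}$, and $y_i=w^{(i)}_i$. By Lemma~\ref{lem:order}(i), it follows that $w^{(i)}=y$ for all $i$.

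Hence $Q$ is a $k$-coloured progression-free set in $\F_p^{mt}$, and its differences lie in $\{0,1\}^{mt}$. Appending $n-mt$ zero coordinates finishes the proof.
\end{proof}

\begin{remark}\label{rem:exponent}
For general $m$, the loss in the exponent is $O(n/m+m^{1+1/\theta}\log n)$. Taking $m=\lfloor n^{\theta/(1+2\theta)}\rfloor$ makes this $O(n^{(1+\theta)/(1+2\theta)}\log n)$. As $p\to\infty$ we have $\theta\to1$, so the exponent $(1+\theta)/(1+2\theta)$ tends to $2/3$.
\end{remark}

\section{Applications and limitations}\label{sec:applications}

\subsection{Applications to removal lemmas and tensors}

For the first application we use the blow-up argument of Bhattacharyya and Xie \cite{BX}; see also \cite[\S3]{FL}.

\begin{proof}[Proof of Corollary~\ref{cor:removal}]
By Theorem~\ref{thm:main}, there is a constant $K>0$ such that $M_k(\F_p^s)\geq p^s\exp(-Ks^{5/6})$ for all $s\geq1$. Put
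\[ s=\bigl\lfloor(K^{-1}\log(1/\varepsilon))^{6/5}\bigr\rfloor, \]
and choose a $k$-coloured progression-free set $Q$ in $\F_p^s$ with $|Q|\geq\varepsilon p^s$. For $n\geq s$, define
\[ X_i=\{e_i\mid e\in Q\}\times\F_p^{n-s}\qquad(i=0,\ldots,k-1). \]
Extending the members of $Q$ by all constant progressions in $\F_p^{n-s}$ gives a matching in $X_0\times\cdots\times X_{k-1}$ of size $|Q|\,p^{n-s}\geq\varepsilon p^n$. On the other hand, the first $s$ coordinates of any progression in this product form a member of $Q$. So the product contains exactly $|Q|\,p^{2(n-s)}\leq p^{-s}p^{2n}$ progressions. By the choice of $s$, this is the required bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tensor}]
Let $Q$ be the set from Theorem~\ref{thm:main}. Restrict the $i$-th variable of $f$ to $\{e_i\mid e\in Q\}$, and index this set by $Q$. By Definition~\ref{def:coloured}(b), the restricted tensor vanishes off the diagonal. Its $|Q|$ diagonal entries are non-zero, because the members of $Q$ have differences in $\{0,1\}^n$.
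\end{proof}

\subsection{What remains open}\label{sec:limits}

Our construction depends on the progressions having non-zero differences, since it is the differences that select the arcs. It does not produce large uncoloured progression-free sets, and there is a simple reason why rigidity alone cannot do so. If $S\subseteq\F_p^n$ contains a line $\{x+\lambda d\mid\lambda\in\F_p\}$, then the $p$ progressions $(x+\lambda d,d)$ have the same marginals as the $p$ constant progressions on that line. So the constant progressions in $S$ can only form a rigid set if $S$ is already free of non-trivial $p$-term progressions.

An exponential bound for the uncoloured problem therefore remains possible. Theorem~\ref{thm:main} shows that, for $k\geq8$ and $p\geq37$, a proof of it must use that all terms come from the same set.

In the coloured problem, we do not know whether $M_k(\F_p^n)=p^{n-o(n)}$ when $4\leq k\leq7$, or when $4\leq k\leq p<37$. Theorem~\ref{thm:six} shows that any exponential saving for $k\in\{6,7\}$ is small when $p$ is large. For $k\in\{4,5\}$ our relays are not available, because each of their two cells uses at least three positions.

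\end{document}
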